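\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\tr}{\mathrm{tr}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\numberwithin{equation}{subsection}

\begin{document}

\title[The limit Newton polygon]{Hitchin morphism, equidistribution of $F$-isocrystals and the limit Newton polygon of local systems over curves}
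\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth projective curve of genus at least two over a finite field of odd characteristic $p$. Consider the $\ell$-adic local systems of rank $r$ which are unramified outside one point, have a primitive $r$-th root of unity as monodromy there, and are fixed by the $n$-th power of Frobenius. We show that as $n\to\infty$ their Newton polygons, at the generic point or at a given rational point, converge in probability to a single polygon. The generic limit polygon is never a straight line, because Frobenius destabilizes bundles. The main step is that the crystalline companions of these local systems equidistribute in the $p$-adic moduli space of connections, at an exponential rate, towards an exponentially mixing measure. The curve need not be general, and $p$ need not be large.
\end{abstract}

\maketitle

\section{Introduction}

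\subsection{The statement of the results}
On a curve of genus $g\geq2$ in characteristic $p$, Frobenius pull-back can make a semistable bundle unstable. Joshi and Pauly \cite{JP} determined how much can be lost in one step: in rank $r$ and degree zero the Harder--Narasimhan polygon stays below the oper polygon $i\mapsto i(r-i)(g-1)$. They compared this with Mazur's inequality for $F$-crystals. For connections which are periodic under Frobenius the same shape bounds the Newton polygon. By Drinfeld and Kedlaya \cite{DK}, who refined an estimate of V.~Lafforgue \cite{VL}, the normalized generic Newton polygon of an irreducible $F$-isocrystal lies below $i\mapsto i(r-i)/2$. These theorems describe the extreme case. The present paper describes the typical one.

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over $k=\FF_q$, of odd characteristic $p$. Let $\infty\in X(k)$ and $U=X-\{\infty\}$, and let $r\geq2$ divide $q-1$. For any curve and any rank prime to $p$ this can be arranged by enlarging $k$. Fix a character $\chi$ of order $r$ of the inertia group at $\infty$. We write $\cE_n$ for the set of isomorphism classes of rank $r$ $\overline\QQ_\ell$-local systems on $U_{\bar k}$ on which this group acts by the scalar $\chi$ and which are fixed by the $n$-th power of Frobenius. Their projectivizations are unramified on $X$. They are the arithmetic counterpart of the twisted character variety, that is, of the case of coprime rank and degree.

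Every $\sigma\in\cE_n$ is irreducible and descends to $U\otimes\FF_{q^n}$, uniquely up to a constant twist. Choose an isomorphism $\overline\QQ_\ell\cong\overline\QQ_p$. Then $\sigma$ has a crystalline companion \cite{Ab}. Let $y$ be a point of $U(k)$ or the generic point of $X$, and let $s_1\geq\dots\geq s_r$ be the slopes of the companion at $y$. We normalize them so that $q^n$ has slope one and $\sum s_i=0$, and we draw the Newton polygon like a Harder--Narasimhan polygon:
$$\sP_y(\sigma):\ i\longmapsto s_1+\dots+s_i .$$
For rational $y$ the $s_i$ are the normalized $p$-adic valuations of the Satake parameters at $y$ of the cuspidal representation attached to $\sigma$.

\begin{thm}\label{A}
There is a polygon $\sP_y^\infty$ such that for every $\varepsilon>0$
$$\lim_{n\to\infty}\frac{\#\{\sigma\in\cE_n\ :\ \max_i|\sP_y(\sigma)(i)-\sP_y^\infty(i)|>\varepsilon\}}{\#\cE_n}=0 .$$
If $y$ is the generic point, then $0<\sP_y^\infty(i)\leq i(r-i)/2$ for $0<i<r$.
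\end{thm}

So the $p$-adic analogue of the vertical Sato--Tate law is a law of large numbers. In particular the local systems whose companion is generically isoclinic have density zero.

The number of Frobenius-fixed local systems has been studied since Drinfeld \cite{Dr}; see Yu \cite{Yu1,Yu2} for arbitrary rank. Deligne \cite{De2} proposed to view them as the periodic points of a dynamical system, namely Frobenius pull-back on the moduli space of connections of a $p$-adic lift of the curve. Esnault and Groechenig \cite{EG} constructed this map on points and related it to the Higgs--de Rham flow of \cite{LSZ}. Abe and Yu \cite{AY} recently constructed it as an \'etale analytic morphism and proved a Lefschetz formula for the number of its periodic points, in much greater generality than ours; see also \cite{OS}. These works count the periodic points. We determine how they are distributed.

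Let $\bM$ be the compact Berkovich space of connections which have an integral structure, and let $\Phi:\bM\to\bM$ be Frobenius pull-back (section \ref{frob}). The set $\cE_n$ is identified with the set of fixed points of $\Phi^n$. Let $\mu_n$ be the image on $\bM$ of the uniform probability measure on this set.

\begin{thm}\label{B}
The measures $\mu_n$ converge weakly to a $\Phi$-invariant probability measure $\mu_\infty$, which is mixing. More precisely, there is $\varepsilon>0$ such that for all model functions $f,f'$ on $\bM$
$$\mu_n(f)=\mu_\infty(f)+O(q^{-n/9}),$$
$$\mu_\infty(f\cdot f'\circ\Phi^j)=\mu_\infty(f)\mu_\infty(f')+O(q^{-\varepsilon j}).$$
\end{thm}

The slopes of $\sP_y^\infty$ are, up to sign, the Lyapunov exponents for $\mu_\infty$ of the Frobenius cocycle at $y$. The measure $\mu_\infty$ is a limit of theta volumes carried by a general fibre of the Hitchin morphism for the $p$-curvature; see \eqref{formula}. This is the morphism whose restriction to opers is the Hitchin--Mochizuki morphism of \cite{JP}.

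Equidistribution of periodic points was proved for rational maps of the $p$-adic line in \cite{FRL}, and for complex H\'enon maps in \cite{BLS,DS}. These results do not apply to $\Phi$, which is a $p$-adic analytic map in dimension $2r^2(g-1)+2$. We do borrow two ideas from the H\'enon case. One is to use a potential for each direction of time: here these are the determinant line bundle, which $\Phi$ multiplies by $q$, and the logarithm of the radius of convergence, which $\Phi$ divides by $q$. The other is to evaluate test functions in the middle of an orbit. We also use model versions of the Bedford--Taylor comparison principle, in the framework of \cite{CL,BFJ}.

The main tool is a weighted Lefschetz formula (Theorem \ref{lefschetz}). It says that the sum of a function over the periodic points equals, up to a power saving, the trace of a weighted algebraic correspondence on the moduli space of flat bundles in characteristic $p$. Such a formula could fail if the periodic points formed very tight $p$-adic clusters. We exclude this by the product formula, applied to values of adjoint $L$-functions. The trace is then controlled by Markman's theorem on tautological classes \cite{Ma}. The action of Frobenius on these classes is the one which appears in \cite{dCMSZ}.

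We use $\chi$ to make the moduli space smooth. We do not treat everywhere unramified $\mathrm{GL}(r)$-local systems, whose moduli space is singular, and we have no closed formula for $\sP^\infty_y$.

\tableofcontents

\section{Generalities}

\subsection{Connections and the Hitchin morphism}
Let $W=W(k)$ and $K=W[1/p]$. We normalize $v(p)=1$ and $|p|=1/p$. Choose a smooth projective lift $\cX$ of $X$ to $W$ and a lift of $\infty$. Let $d$ be prime to $r$ and divisible by $p$; every class in $(\mathbb Z/r)^\times$ has such a representative. The letter $C$ denotes constants which depend only on the fixed data and may change from line to line.

A \emph{connection} over a $W$-scheme $S$ is a bundle of rank $r$ and degree $d$ on $\cX_S$ with a relative connection $\nabla$ having a logarithmic pole at $\infty$ with scalar residue $-d/r$. In characteristic zero a horizontal subbundle of rank $r'$ has degree $r'd/r$, so every connection is irreducible. In characteristic $p$ the residue vanishes, so a connection is an ordinary flat bundle, and it is stable as soon as it is semistable.

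Stable connections have a fine quasi-projective moduli space $M$ over $W$ \cite{Si,La}. Let $H$ be a universal bundle and $H_\infty$ its restriction to $\infty\times M$. The polarization given by invariant theory is a multiple of
$$\Theta=(\det R\Gamma(H))^{-r}\otimes(\det H_\infty)^{d+r(1-g)} .$$
Since $p\nmid r$, we have $\End H=\cO\oplus\End^0H$. Stability and duality give $H^2_{dR}(\End^0H)=0$, and rank one connections are unobstructed. So $M$ is smooth, of relative dimension $2N$, where
$$N=r^2(g-1)+1 .$$
The characteristic polynomial of the $p$-curvature defines the Hitchin morphism $h:M_k\to\mathbb A^N_k$. It is proper, with fibres of dimension $N$ \cite{LP,Gr}. We put $\cN=h^{-1}(0)$.

Let $O$ be the ring of integers of a finite extension of $K$, with uniformizer $\varpi$. A \emph{lattice} in a connection over $O[1/p]$ is a connection over $O$ with this generic fibre. If a lattice exists, then by Langton's theorem \cite[Theorem 5.1]{La} there is one with stable reduction, unique up to a scalar.

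Let $\bM$ be the Berkovich generic fibre of the $p$-adic completion of $M$. It is compact. A \emph{model} is a normal flat $W$-scheme $M'$ with a projective morphism $\pi:M'\to M$ which is an isomorphism over $K$. An ideal $\mathfrak a$ on a model which contains a power of $p$ gives a function $v(\mathfrak a)$ on $\bM$, the least valuation of a local generator. Rational linear combinations of these are the \emph{model functions}. They are stable under $\max$ and dense in $C^0(\bM)$ \cite{Gu}. The ideal $(p,h)$ of $\cN$ gives the model function
$$w=v(p,h):\bM\longrightarrow[0,1].$$

\subsection{The Frobenius morphism}\label{frob}
Let $F$ be the $q$-power Frobenius of $X$. Choose local $W$-linear lifts of $F$, of the form $t\mapsto t^q$ at $\infty$. For a connection $E$ over a $p$-adic formal scheme the local pull-backs are glued by Taylor series, which converge because $p$ is odd. The result $F^*E$ has residue $-qd/r$, so
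$$F^\sharp E=F^*E\otimes\cO\bigl(-\tfrac{(q-1)d}{r}\,\infty\bigr)$$
is again a connection. Compare the next statement with \cite[\S\S6--7]{AY}.

\begin{prop}\label{Phi}
The operation $F^\sharp$ defines an analytic morphism $\Phi:\bM\to\bM$ with the following properties.
\begin{enumerate}
\item $w\circ\Phi=1$.
\item $\Phi$ is an isomorphism onto a compact analytic domain.
\item There is an integer $c$ such that $x\equiv x'\bmod p^{a+c}$ implies $\Phi x\equiv\Phi x'\bmod p^a$.
\end{enumerate}
\end{prop}

\begin{proof}
The generic fibres of $F^\sharp H$ are stable, so we get a morphism from $\bM$ to the analytification of $M_K$. It takes values in $\bM$ by Langton's theorem.

(1) Let $t$ be an \'etale coordinate and $\partial=d/dt$. At the generic point of $X$ two lattices have bases of the form $(e_i)$ and $(\varpi^{a_i}e_i)$. The matrices of $\nabla(\partial)^p$ in these bases are conjugate by a constant diagonal matrix, and modulo $p$ they are the matrices of the $p$-curvature. For the lattice $F^\sharp H_x$ this matrix vanishes modulo $p$. So $h(\Phi x)\equiv0\bmod p$.

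(2) Let $E=\Hom(H_x,H_{x'})$, where $x,x'$ are points with values in a finite flat $W$-algebra. It has no pole. Work on a chart where $t$ is a unit and $F^*t=t^q$. A section of $F^*E$ is a sum $\sum_{0\le i<q}t^i\otimes e_i$, and $t\nabla(\partial)$ acts on $e_i$ by $i+q\,t\nabla(\partial)$. This operator is injective for $i\neq0$, since $|i|>|q|$. Hence every horizontal section of $F^*E[1/p]$ comes from $E[1/p]$, and $\Phi$ is a monomorphism. A monomorphism between smooth spaces of the same dimension is \'etale, and therefore an open immersion of rigid spaces.

(3) By Raynaud's theorem $\Phi$ is induced by a morphism from the completion of a model $M'$. This model is the blow-up of an ideal containing some $p^c$. Points congruent modulo $p^{a+c}$ in $M$ are congruent modulo $p^a$ in $M'$.
\end{proof}

By \cite[Corollary 5.4]{BL}, part (2) implies that every $\Phi^n$ is induced by an open immersion between the completions of two models. Both may be taken to dominate given models.

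\subsection{Periodic points}
We put $\Fix_n=\{x\in\bM(\overline K):\Phi^nx=x\}$. The first two parts of the following proposition are known \cite[\S3, \S7.3]{AY}.

\begin{prop}\label{weil}
\begin{enumerate}
\item For the class of $d$ determined by $\chi$, crystalline companions give a bijection $\cE_n\cong\Fix_n$.
\item For $x\in\Fix_n$ we have $\det(1-d\Phi^n_x)\neq0$. In particular $\Fix_n$ is finite.
\item Put $\rho(x)=\max\bigl(0,v(\det(1-d\Phi_x^n))\bigr)$. Summing over $d\in(\mathbb Z/r)^\times$, we have
$$\sum_d\sum_{x\in\Fix_n}\rho(x)\leq Cn\sum_d\#\Fix_n .$$
\end{enumerate}
\end{prop}

\begin{proof}
A point of $\Fix_n$ is a connection with a Frobenius structure over $\FF_{q^n}$, unique up to a scalar. So it is an irreducible $F$-isocrystal on $U\otimes\FF_{q^n}$. It extends across $\infty$ after a local twist by a Kummer isocrystal of order $r$, hence it is overconvergent. Conversely such an $F$-isocrystal gives a connection over $\overline K$. This has a $\nabla$-stable lattice at the generic point of $X$, and so it has a lattice by reflexive extension. Companions \cite{Ab,LL} respect Kummer twists and the property of being unramified at $\infty$. This gives (1).

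The tangent space at $x$ is $H^1_{rig}(X,\End H_x)$, and $d\Phi_x^n$ is its Frobenius. So $P_x(T)=\det(1-T\,d\Phi^n_x)$ is the numerator of the $L$-function of $\End H_x$, whose denominator is $(1-T)(1-q^nT)$. By \cite{Ab,LL,De1} its inverse roots are algebraic, integral outside $p$, and of complex absolute value $q^{n/2}$. This gives (2).

Passing to companions under $\mathrm{Gal}(\overline\QQ/\QQ)$ permutes the union of the sets $\Fix_n$ over all $d$, and conjugates the polynomials $P_x$. Hence $\prod_d\prod_xP_x(1)$ is a non-zero element of $\mathbb Z[1/p]$. Its valuation is at most $\log_p$ of its real absolute value, and each factor has complex absolute value at most $(1+q^{n/2})^{2N}$. Finally $v(P_x(1))\geq-Cn$ by Proposition \ref{Phi}(3). This gives (3).
\end{proof}

\subsection{The action on cohomology}\label{coh}
We write $H^*(M)=H^*(M_{\bar k},\overline\QQ_\ell)$ and identify $\overline\QQ_\ell$ with $\mathbb C$. Traces are alternating sums. A cycle of dimension $2N$ on $M_k\times M_k$ with support in $M_k\times\cN$ acts on $H^*(M)$ by pull-back from the second factor and proper push-forward to the first. Its class lies in $H^*(M)\otimes H^*_{\cN}(M)$. The K\"unneth formula therefore gives the usual Lefschetz formula: for such cycles $\Gamma_1,\dots,\Gamma_s$, the trace $\tr(\Gamma_1^*\cdots\Gamma_s^*)$ is the intersection number of $\Gamma_1\times\dots\times\Gamma_s$ with the cyclic diagonal.

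Let $\mathrm{ch}_j^{(i)}$, for $i=0,1,2$, stand for the K\"unneth components along $H^i(X)$ of the part of degree $2j$ of
$$\mathrm{ch}(H)\cdot\exp\bigl(-(c_1(H_\infty)+d[\infty])/r\bigr).$$
They have degree $2j-i$. We have $\mathrm{ch}_1^{(0)}=\mathrm{ch}_1^{(2)}=0$, and Riemann--Roch gives $\theta:=c_1(\Theta)=-r\,\mathrm{ch}_2^{(2)}$.

\begin{prop}\label{spectrum}
The classes $\mathrm{ch}_j^{(i)}$ generate $H^*(M)$, and the action of $F^*$ on $H^*(X)$ induces a ring endomorphism $V$ of $H^*(M)$. Moreover:
\begin{enumerate}
\item if $\Phi^n$ is defined on the model $M'$, the cycle $(\pi,\Phi^n)_*[M'_k]$ acts as $V^n$;
\item $q^N$ is a simple eigenvalue of $V$, with eigenvector $\theta^N$, and all other eigenvalues have absolute value at most $q^{N-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
For Higgs bundles over $\mathbb C$ the generation is Markman's theorem \cite{Ma}. There the cohomology is the tensor product of $H^*(\mathrm{Jac})$, generated by $\mathrm{ch}_1^{(1)}$, with the cohomology of the $\mathrm{PGL}(r)$-moduli space \cite[\S1.1]{dCMSZ}. The second factor vanishes in degree one and in degrees above $2(N-g)$.

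These facts pass to $M_{\bar k}$ through the moduli space of stable $\lambda$-connections with residue $-\lambda d/r$ (compare \cite{dCZ}). It is smooth over $\mathbb A^1_W$ by the argument given for $M$. By Langton's theorem the $\mathbb G_m$-action has limits at zero, and its fixed locus is proper over $W$; this locus is also smooth. The Bia\l ynicki-Birula strata are affine space bundles over the product of the fixed locus with $\mathbb A^1$. So the cohomology sheaves of the family become constant over the maximal unramified extension of $W$ and commute with base change.

(1) The bundle $\mathbb H=H^{\otimes r}\otimes(\det H_\infty)^{-1}(-d\infty)$ does not depend on the choice of $H$, and its Chern character is the $r$-th power of the one above. On the completion of $\cX\times M'$ the bundles $\Phi^{n*}\mathbb H$ and $\pi^*F^{n*}\mathbb H$ have isomorphic generic fibres. On a flat formal $W$-scheme, the class of the reduction of a bundle in the Grothendieck group of coherent sheaves depends only on its generic fibre. Apply this on $\cX^j\times M'$ to tensor products of exterior powers of the pull-backs of our two bundles. Taking leading terms in the Riemann--Roch theorem \cite[18.3]{Fu}, we see that a polynomial in their Chern classes has the same cap product with $[X^j\times M'_k]$ for both bundles. Push forward by $\pi$ and take K\"unneth components. It follows that the cycle acts on every polynomial in the generators by applying $F^{n*}$ to each generator. This shows that $V$ exists and proves (1).

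(2) The eigenvalues on $\mathrm{ch}_j^{(i)}$ have absolute value $q^{i/2}$, and $i\leq 2j-i$ for the non-zero generators. Equality holds only for $\mathrm{ch}_1^{(1)}$ and $\theta$. There is no cohomology above degree $2N$. So eigenvalues of absolute value greater than $q^{N-1/2}$ occur only on the span of the monomials of degree $2N$ in $\mathrm{ch}_1^{(1)}$ and $\theta$. Let $\theta'$ be the component of $\theta$ in the second tensor factor. This span is $H^{2g}(\mathrm{Jac})\otimes\theta'^{\,N-g}$, so it has dimension at most one. It contains $\theta^N$, which is non-zero on the fibres of $h$.
\end{proof}

We put $B=q^{-N}V$ and let $\Pi=\lim B^n$. It is a projector of rank one, with image spanned by $\theta^N$.

\section{Positivity on models}

\subsection{Intersection measures}\label{measures}
Fix $s\geq1$ and put $P=M^s$ and $D=2Ns$. We define the Berkovich space $\bP$, its models and its model functions as for $M$. Let $\theta_i$ be the pull-back of $\theta$ from the $i$-th factor. On $P$ we write $\theta=\sum\theta_i$ and $w(x)=\min_iw(x_i)$.

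A component $Y$ of the special fibre of a model has a multiplicity $m_Y$ and defines a point of $\bP$, also written $Y$. If $w(Y)>0$, then $Y$ lies over $\cN^s$ and is proper. A \emph{class} is a $\QQ$-line bundle on the special fibre of some model, up to pull-back to other models and up to equality of degrees on proper curves. It is \emph{nef} if these degrees are non-negative, and $\alpha\le\beta$ means that $\beta-\alpha$ is nef. Analytic morphisms pull nef classes back to nef classes. A model function $f$ defines the $\QQ$-Cartier divisor $D_f=\sum m_Yf(Y)Y$ on a suitable model, and $dd^cf$ denotes its class. Every model carries an ample class of the form $A\theta+dd^cf$.

The class $-dd^cw$ is nef. Indeed on a proper curve it is a line bundle quotient of the pull-back of the ideal $(p,h)$. Either $p$ gives a non-zero section of it, or it is generated by the components of $h$, which are global functions on $P_k$.

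Following \cite{CL}, we attach to $D$ classes the finitely supported measure
$$\alpha_1\cdots\alpha_D=\sum_{Y\text{ proper}}m_Y\,(\alpha_1\cdots\alpha_D\cdot Y)\,\delta_Y .$$
It does not depend on the model. It is positive for nef classes, and it is compatible with open immersions of formal models and with finite extensions of $W$. If one factor is $dd^cf$ and $D_f$ has proper support, the intersection numbers make sense for all $Y$, and we then sum over all $Y$. We allow Chern classes of vector bundles among the other factors.

\begin{lem}\label{stokes}
Let $S$ have degree $D-1$ and let $f,f'$ be model functions.
\begin{enumerate}
\item If $D_f$ has proper support, then $\int f'\,dd^cf\cdot S=\int f\,dd^cf'\cdot S$. In particular $dd^cf\cdot S$ has total mass zero.
\item If moreover $f\geq0$ and $S$ is a product of nef classes, then $dd^cf\cdot S\geq0$ on $\{f=0\}$.
\item If $S$ is a product of nef classes and $\{f>0\}\subset\{w>0\}$, then $\int_{f>0}dd^cf\cdot S\leq0$.
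\item If $\alpha+dd^cf$ and $\alpha+dd^cf'$ are nef, so is $\alpha+dd^c\max(f,f')$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the commutativity of the intersection of Cartier divisors \cite[2.4, 20.1]{Fu}, together with the fact that the special fibre is principal. In (2) the divisor $D_f$ is effective and does not contain $Y$. Put $f^\pm=\max(\pm f,0)$. On a model where both are defined, $D_{f^+}$ and $D_{f^-}$ are disjoint. So (3) follows from (1) and (2) applied to $f^+$. For (4) write $\max(f,f')=f+(f'-f)^+=f'+(f'-f)^-$. A curve fails to lie in one of these two disjoint effective divisors, and then meets it non-negatively.
\end{proof}

\begin{lem}\label{content}
Let $\fU$ be a non-empty affine open subset of the completion of $\cX$, or let $\fU=\mathrm{Spf}\,W$. Let $\cV$ be a vector bundle on the formal product $\fU\times M'$, and let $\xi$ be a section of $\cV[1/p]$ whose Gauss norm $\|\xi(x)\|$ along $\fU$ is non-zero for all $x\in\bM$. Then $\log_p\|\xi\|$ is a model function. Suppose that for every geometric point $z$ of $\fU_k$ and every smooth proper curve mapping to $M'_{\bar k}$, the line subbundles of $\cV_z$ on this curve have degree at most that of $\alpha$. Then $\alpha+dd^c\log_p\|\xi\|$ is nef.
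\end{lem}

\begin{proof}
We may assume that $\xi$ is integral. Since $\cO(\fU)$ is topologically free over $W$, the coefficients of $\xi$ generate an open ideal $\mathfrak b$ on $M'$, and $\log_p\|\xi\|=-v(\mathfrak b)$. After a blow-up $\mathfrak b$ is invertible. Then $\xi$ is a map $\mathfrak b^{-1}\to\cV$ which is non-zero on each fibre of $\fU_k\times M'_k\to M'_k$. On a given curve it is therefore non-zero for some $z$.
\end{proof}

\subsection{The determinant line bundle}\label{det}
For a coherent sheaf $T$ on the special fibre of $\cX_O$ put $\deg_0T=\deg T-\frac dr\,\mathrm{rk}\,T$. Extend this additively to sheaves killed by a power of $\varpi$. For lattices $E'\subset E$ define
$$\delta(E',E)=v(\varpi)\deg_0(E/E').$$
Since $\delta(\varpi E,E)=0$, this extends to all pairs of lattices in a connection, and it does not change when either is rescaled. We have
\begin{equation}\label{cocycle}
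\delta(E'',E)=\delta(E'',E')+\delta(E',E),\qquad\delta(F^\sharp E',F^\sharp E)=q\,\delta(E',E).
\end{equation}
If $E$ has stable reduction, then $\delta(E',E)\geq0$, because the layers of the $\varpi$-adic filtration of $E/E'$ are horizontal quotients of $E/\varpi E$. The function
$$e(x)=\delta(F^\sharp H_x,H_{\Phi x})\geq0$$
measures how far Frobenius destabilizes the lattice $H_x$.

\begin{prop}\label{theta}
The function $e$ is a model function, and $\Phi^*\theta=q\theta-r\,dd^ce$. Consequently
\begin{equation}\label{un}
\Phi^{n*}\theta=q^n\theta+dd^cu_n,\qquad u_n=-r\sum_{j<n}q^{n-1-j}e\circ\Phi^j,\qquad|u_n|\leq Cq^n .
\end{equation}
If the reduction of $\Phi x$ has non-zero $p$-curvature, then $e(x)\geq1/r$.
\end{prop}

\begin{proof}
The line bundle $\Theta$ is unchanged when $H$ is twisted by a line bundle on the base. So $\Phi^*\Theta$ and the bundle $\Theta$ of the family $F^\sharp H$ have the same generic fibre, and they differ by a vertical Cartier divisor. At an $O$-point write $E'=F^\sharp H_x\subset E=H_{\Phi x}$. Riemann--Roch gives $\Theta(E)=\varpi^{r\deg_0(E/E')}\Theta(E')$, so this divisor is $D_{-re}$. On proper curves of the special fibre the bundle $\Theta$ of $F^\sharp H$ has the degree of $q\theta$, because $\theta=-r\,\mathrm{ch}_2^{(2)}$.

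It suffices to prove the last assertion at $O$-points. Scale $E'$ so that its elementary divisors at the generic point of $X$ are $\varpi^{a_i}$ with $0=a_1\leq\dots\leq a_r$. If $v(\varpi^{a_r})<1$, the proof of Proposition \ref{Phi}(1) shows that $E/\varpi E$ has zero $p$-curvature. So $v(\varpi^{a_r})\geq1$. The first $a_r$ layers of $E/E'$ have rank strictly between $0$ and $r$, so by stability each has $\deg_0\geq1/r$.
\end{proof}

\subsection{The radius of convergence}
Fix a chart $\fU$ away from $\infty$ with an \'etale coordinate $t$ which is a unit. Let $|\nabla(\partial)|_{sp}$ be the spectral norm of $\nabla(\partial)$ on $H_x$ for the Gauss norm, and put
$$G(x)=\frac1{p-1}+\log_p|\nabla(\partial)|_{sp}\ \in\ \Bigl[0,\frac1{p-1}\Bigr].$$
So $p^{-G(x)}$ is the generic radius of convergence. Put $c_2=\frac1{p-1}$ and $c_1=c_2-\frac1{pr}$.

\begin{prop}\label{radius}
\begin{enumerate}
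\item $G\circ\Phi=G/q$.
\item $G\leq c_1$ on $\{w=1\}$, and $G=c_2$ on $\{w=0\}$.
\item For every rational $\varepsilon>0$ there is a model function $G'$ such that $|G'-G|\leq\varepsilon$ and $\varepsilon\theta+dd^cG'$ is nef.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the theorem of Christol and Dwork that pull-back by $t\mapsto t^p$ changes a radius $R>p^{-p/(p-1)}$ into $R^{1/p}$ \cite[Chapter 10]{Ke}. If $w=1$, then $\nabla(\partial)^{pr}\equiv0\bmod p$ by Cayley--Hamilton. If $w=0$, the $p$-curvature of the reduction is not nilpotent, so all powers of $\nabla(\partial)$ have norm one. This gives (2).

Let $J$ be a power of $p$ and put $G_J=\log_p\max_{j\leq J}\|\nabla(\partial)^j/j!\|$. Then
$$JG-1\leq G_J\leq JG+(r-1)\log_pJ .$$
The first inequality holds because a norm dominates the spectral norm. The second is the Dwork--Robba bound \cite[Chapter 18]{Ke}. Now $p^{G_J}$ is the norm of the Taylor isomorphism on the $J$-th neighbourhood of the diagonal of $\fU$. This is a section of an iterated extension of copies of $\End H$. Since $\Theta$ is ample, there is one $A$ such that all the bundles $\End H_z$ on $M_{\bar k}$ are subbundles of sums of copies of $\Theta^A$. By Lemma \ref{content} the class $A\theta+dd^cG_J$ is nef for every $J$. Take $G'=G_J/J$ with $J$ large.
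\end{proof}

\subsection{Test functions}

\begin{defi}
Let $A\geq1$. A model function $\varphi$ on $\bP$ has \emph{level} $A$ if $|\varphi|\leq A$, the class $A\theta+dd^c\varphi$ is nef, and $\varphi$ takes the same value at points congruent modulo $p^A$. We write $\cT_A$ for the set of differences of two uniform limits of functions of level $A$.
\end{defi}

\begin{lem}\label{test}
Every model function lies in some $\cT_A$. If $f,f'\in\cT_A$, then $f\pm f'$ and $|f|$ lie in $\cT_{CA}$, the product $ff'$ lies in $\cT_{CA^2}$, and $f\circ\Phi^j$ lies in $\cT_{CAq^j}$.
\end{lem}

\begin{proof}
For the first assertion add to $dd^cf$ a large multiple of an ample class $A\theta+dd^c\varphi$. Level $A$ is preserved by maxima, by Lemma \ref{stokes}(4), and $|\varphi-\varphi'|=2\max(\varphi,\varphi')-\varphi-\varphi'$. For products we may assume $\varphi,\varphi'\geq0$. We then use $2\varphi\varphi'=(\varphi+\varphi')^2-\varphi^2-\varphi'^2$, and the fact that $\varphi^2$ is a uniform limit of finite maxima of the functions $2a\varphi-a^2$ with $0\leq a\leq\sup\varphi$. Finally \eqref{un} and Proposition \ref{Phi}(3) show that $\varphi\circ\Phi^j+Au_j$ and $Au_j$ have level $CAq^j$.
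\end{proof}

\section{Masses along an orbit}

\subsection{Statement of the result}\label{setup}
Let $n_1,\dots,n_s\geq4$ be integers. Put $n=\sum n_i$, $m=\min n_i$ and $m_i=\lfloor n_i/2\rfloor$. We define two endomorphisms of $\bP$:
\begin{align*}
\Psi(x_1,\dots,x_s)&=(\Phi^{n_s}x_s,\Phi^{n_1}x_1,\dots,\Phi^{n_{s-1}}x_{s-1}),\\
\Lambda(x_1,\dots,x_s)&=(\Phi^{m_1}x_1,\dots,\Phi^{m_s}x_s).
\end{align*}
A fixed point of $\Psi$ is an orbit of period $n$ cut into $s$ segments, and $\Lambda$ gives the midpoints of the segments. Constants may depend on $s$, but not on the $n_i$.

\begin{prop}\label{mass}
Put $\gamma=\theta-dd^cw$ and $\alpha=\gamma+\Psi^*\theta$. Let $\eta=A\theta+dd^cf$ be nef, with $|f|\leq A$. Then
$$\int_{w>0}\alpha^D\leq Cq^{Nn},\qquad\int_{w>0}\alpha^{D-1}\cdot\Lambda^*\eta\leq CA\,q^{Nn-m/2}.$$
\end{prop}

\subsection{Proof of Proposition \ref{mass}}
We move all classes to the midpoints, where both ends of the $i$-th segment contribute classes of size $q^{n_i/2}$.

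\emph{Step 1.} Represent the diagonal action of $\Phi$ on $\bP$ by an open immersion of formal models, with $\gamma$ defined on the source. An ample class on the target restricts to an ample class on the source. So there is a fixed nef class $\omega=A_0\theta+dd^c\varphi_0$ with $\gamma\leq\Phi^*\omega$. The image of $\Phi$ lies in $\{w=1\}$. We may therefore replace $\gamma$ by $\omega$ and the domain of integration by $\{w=1\}$, if we lower all $n_i$ and $m_i$ by one. We keep the same notation for the lowered integers.

\emph{Step 2.} By \eqref{un} we can write
$$\omega=\Lambda^*\omega'+dd^c\varphi,\qquad\omega'=A_0\sum q^{-m_i}\theta_i\leq A_0\theta,\qquad|\varphi|<C_0,$$
with $C_0$ independent of the $n_i$. Put $\varepsilon=(c_2-c_1)/4$. By Proposition \ref{radius}(3) there are model functions $G'_i$ on $\bM$ with $q^{m_i}|G'_i-G|\leq\varepsilon$ and $\theta+q^{m_i}dd^cG'_i$ nef. Define
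$$b_i(x)=\max\bigl(q^{m_i}G'_i(x_i)-c_1-\varepsilon,\,0\bigr),\qquad\gamma_i=\theta_i+dd^cb_i,\qquad b=\sum b_i\circ\Lambda .$$
The classes $\gamma_i$ are nef, and $|b_i|\leq Cq^{m_i}$. By Proposition \ref{radius}(1) and (2), $b$ vanishes on $\{w=1\}$ and $b\geq2\varepsilon$ on $\{w=0\}$. So the sets $K_j=\{b\leq j\varepsilon/D\}$ satisfy
$$\{w=1\}\subset K_0\subset\dots\subset K_D\subset\{w>0\}.$$
Put $C_1=2C_0D/\varepsilon$. The function $\varphi+C_0-C_1(b-j\varepsilon/D)$ is positive on $K_j$ and negative outside $K_{j+1}$. For any product $S$ of nef classes, Lemma \ref{stokes}(3) applied to this function gives
$$\int_{K_j}\omega\cdot S\leq C\int_{K_{j+1}}\Lambda^*\Bigl(\theta+\sum\gamma_i\Bigr)\cdot S .$$
After at most $D$ applications of this inequality, all classes are pull-backs by $\Lambda$.

\emph{Step 3.} The map $\Lambda$ is an open immersion with image in $\{w=1\}$. So it remains to bound the integral over $\{w=1\}$ of a monomial of degree $D$, or of $\eta$ times a monomial of degree $D-1$, in the classes
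$$\theta_i,\qquad\gamma_i,\qquad\Phi^{(n_i-m_i)*}\theta_i .$$
Each of these is nef and has the form $A'\theta_i+dd^c\varphi'$ with $|\varphi'|\leq A'\leq Cq^{n_i/2}$, after we enlarge it by a multiple of $\theta_i$. It comes from the $i$-th factor. A non-zero monomial therefore contains at most $2N$ classes with a given index $i$.

Put $t_j=1-j/(2D)$. The function $\varphi'+2A'+6DA'(w-t_j)$ is positive on $\{w\geq t_j\}$ and is not positive on $\{w\leq t_{j+1}\}$. Lemma \ref{stokes}(3) gives
$$\int_{w\geq t_j}(A'\theta_i+dd^c\varphi')\cdot S\leq CA'\int_{w\geq t_{j+1}}\gamma\cdot S,$$
and likewise for $\eta$, with $A$ in place of $A'$. After $D$ steps we reach the constant $\int_{w\geq1/2}\gamma^D$. The accumulated factor is at most $C\prod_i(q^{n_i/2})^{2N}=Cq^{Nn}$ in the first case. In the second case one factor $q^{n_i/2}$ is replaced by $A$. \qed

\section{A weighted Lefschetz formula}

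\subsection{Statement of the result}
Let $f$ be a continuous function on $\bM$, and let $M'$ be a model on which $\Phi^l$ is defined. We denote by $B_l(f)$ the operator on $H^*(M)$ given by the real cycle
$$q^{-Nl}\sum_Ym_Y\,f\bigl(\Phi^{\lfloor l/2\rfloor}Y\bigr)\,(\pi,\Phi^l)_*[Y].$$
It does not depend on the model, and $B_l(1)=B^l$. We keep the notation of section \ref{setup}.

\begin{thm}\label{lefschetz}
We have $\#\Fix_n=\tr(V^n)=q^{Nn}(1+O(q^{-n/2}))$. If the function $f(x)=f_1(x_1)\cdots f_s(x_s)$ lies in $\cT_A$, then
$$q^{-Nn}\sum_{\Psi x=x}f(\Lambda x)=\tr\bigl(B_{n_1}(f_1)\cdots B_{n_s}(f_s)\bigr)+O(A^2n\,q^{-m/4}).$$
\end{thm}

The first assertion is a form of the counting formula proposed by Deligne; compare \cite{AY}. It comes out of the proof of the second.

\subsection{Thickening the diagonal}
For a component $Y$ of a model on which $\Psi$ is defined, let $(Y\cdot\Delta)$ be the degree of the refined pull-back of the diagonal under $(\pi,\Psi):Y\to P_k\times P_k$. The intersection lies over $\cN^s$, so it is proper. Put
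$$\nu_0=\sum_Ym_Y(Y\cdot\Delta)\,\delta_Y .$$
This measure does not depend on the model. We compute it on the normalization of a product of models and use section \ref{coh}. This shows that the trace in the theorem is $q^{-Nn}\nu_0(f\circ\Lambda)$, and that $\nu_0(1)=\tr(V^n)$. By linearity and uniform approximation it suffices to compare $\nu_0(f\circ\Lambda)$ with the sum over fixed points when $f$ is any model function of level $A$ on $\bP$.

Let $I$ be the pull-back by $(\pi,\Psi)$ of the ideal of the diagonal. Let $L\geq1$ be an integer and put $\tau=v(I,p^L)$, so that $0\leq\tau\leq L$. Since $w\circ\Psi=1$, we have
\begin{equation}\label{tauw}
\min(\tau,1)\leq w .
\end{equation}
In particular $D_\tau$ has proper support. We work on a model where $(I,p^L)$ is invertible. Let $T$ be the pull-back by $\pi$ of the tangent bundle of $P$, and define
$$\nu_L=c_D\bigl(T(-D_\tau)\bigr)\big|_{\{\tau>0\}},\qquad Q=\sum_{j=1}^Dc_{D-j}(T)\,(-dd^c\tau)^{j-1}.$$
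Since $\Theta$ is ample, the ideal of the diagonal becomes globally generated after a fixed twist. So there is a constant $A_1$ such that
$$\beta:=A_1(\theta+\Psi^*\theta)-dd^c\tau\ \geq\ \theta+\Psi^*\theta .$$
A fixed twist of $T$ by $\Theta$ is globally generated as well. By \cite[Example 12.1.7]{Fu}, the intersection of $c_j(T)$ with nef classes on a proper variety is then bounded in absolute value by that of $C\theta^j$.

\begin{lem}\label{beta}
Proposition \ref{mass} holds with $\beta$ in place of $\alpha$, uniformly in $L$.
\end{lem}

\begin{proof}
Let $S$ be a product of nef classes. By \eqref{tauw} the divisor of $(w-\tau)^-$ is disjoint from that of $1-w$, hence from every $Y$ with $w(Y)=0$. So Lemma \ref{stokes} gives
$$\int_{w>0}-dd^c\tau\cdot S=\int_{w=0}dd^c\tau\cdot S\leq\int_{w=0}dd^cw\cdot S=\int_{w>0}-dd^cw\cdot S .$$
We can thus replace the factors $\beta$ by $C\alpha$ one at a time.
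\end{proof}

\begin{lem}\label{compare}
We have $\nu_L(1)=\nu_0(1)$ and $|\nu_0(f\circ\Lambda)-\nu_L(f\circ\Lambda)|\leq CLA\,q^{Nn-m/2}$.
\end{lem}

\begin{proof}
We use the excess formula \cite[Proposition 6.1]{Fu}. If $\tau(Y)>0$, then $Y$ maps into the diagonal and $(Y\cdot\Delta)=c_D(T)\cdot Y$. If $\tau(Y)=0$, the inverse image of the diagonal is the Cartier divisor $D_\tau\cap Y$, and $(Y\cdot\Delta)=dd^c\tau\cdot Q\cdot Y$. As $c_D(T(-D_\tau))=c_D(T)-dd^c\tau\cdot Q$, we obtain $\nu_0-\nu_L=dd^c\tau\cdot Q$. By Lemma \ref{stokes}(1) this has mass zero, and
$$\nu_0(f\circ\Lambda)-\nu_L(f\circ\Lambda)=\int\tau\,\Lambda^*dd^cf\cdot Q .$$
Now $dd^cf$ is the difference of the nef classes $A\theta+dd^cf$ and $A\theta$, and against nef classes $Q$ is bounded by $C\beta^{D-1}$. We conclude by Lemma \ref{beta}.
\end{proof}

\begin{lem}\label{negative}
The measure $\nu_L$ is supported on $\{\tau=L\}$, and its negative part has mass at most $Cq^{Nn}/L$.
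\end{lem}

\begin{proof}
If $0<\tau(Y)<L$, the section $p^L$ of $\cO(-D_\tau)$ vanishes on $Y$. So $I$ generates $\cO(-D_\tau)|_Y$, which is therefore a quotient of $T^\vee|_Y$. Then $T(-D_\tau)|_Y$ has a nowhere vanishing section, and its top Chern class is zero. This proves the first assertion.

On the support of $D_\tau$ the maps $\pi$ and $\Psi$ agree, so $\Psi^*\theta=\theta$ there. Expanding the Chern class we find $\nu_L\geq\beta^D-C\,\theta\cdot\beta^{D-1}$ on $\{\tau=L\}$. By \eqref{un} we also have
$$\theta_i=q^{-n_i}\theta_{i+1}-dd^c\bigl(q^{-n_i}u_{n_i}(x_i)\bigr)$$
on this support, with indices modulo $s$. Solving this system gives $\theta=dd^c\varphi$ there, for a model function $\varphi$ with $|\varphi|\leq C$. Hence
$$L\int_{\tau=L}\theta\cdot\beta^{D-1}\leq\int\tau\,dd^c\varphi\cdot\beta^{D-1}=\int\varphi\,dd^c\tau\cdot\beta^{D-1}.$$
The measure $dd^c\tau\cdot\beta^{D-1}$ has mass zero, is positive on $\{\tau=0\}$, and is at least $-\beta^D$ on $\{\tau>0\}$. By Lemma \ref{beta} its total variation is at most $Cq^{Nn}$.
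\end{proof}

\subsection{Proof of Theorem \ref{lefschetz}}
We extend $W$ so that all fixed points of $\Psi$ are rational. This does not affect the estimates above. Let $x$ be a fixed point, and identify its residue class with the open unit polydisc, with coordinates $z$ centred at $x$. By Proposition \ref{Phi}(3), $\Psi$ maps $\{v(z)\geq cn+1\}$ into $\{v(z)\geq1\}$. So
$$\Psi(z)-z=Jz+\cdots,$$
where the coefficients of degree $i$ have valuation at least $-i(cn+1)$. We have $\det J=\pm\det(1-d\Phi^n_{x_1})$. Hence the entries of $J^{-1}$ have valuation at least $-\rho(x_1)-Cn$.

Call $x$ \emph{good} if $L\geq C_2(n+\rho(x_1))$, where $C_2$ is a large constant. Then $J^{-1}(\Psi-\mathrm{id})$ is an automorphism of the ball $\mathbf B_x=\{v(z)\geq L/2\}$, and $J\mathbf B_x$ contains $\{v\geq L-1\}$. On the inverse image of this last set the functions $z'=p^{-L}(\Psi(z)-z)$ are coordinates, $T$ is trivial, and $\tau=L-\log_p\max(1,|z'|)$. So the restriction of $\nu_L$ to $\mathbf B_x$ is $(dd^c\log_p\max(1,|z'|))^D$. This is the unit mass at the Gauss point of $\{|z'|\leq1\}$. The balls $\mathbf B_x$ of the good points are disjoint, since they have the same radius and each contains one fixed point.

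Fix the $n_i$, and fix balls $\mathbf B_x$ belonging to one value of $L$ for which all points are good. The computation applies to these same balls for every larger $L$. By compactness they cover $\{\tau=L\}$ when $L$ is large enough. Hence $\#\Fix_n=\nu_L(1)=\tr(V^n)$. With Proposition \ref{spectrum} this proves the first assertion, for every $d$.

Now take $L=\lceil2C_2(n+A)q^{m/4}\rceil$. By Proposition \ref{weil}(3), at most $Cnq^{Nn}/L$ fixed points are not good. By Proposition \ref{Phi}(3), $f\circ\Lambda$ is constant on every $\mathbf B_x$. Consider the restriction of $\nu_L$ to the complement of the good balls. Its total mass is the number of points which are not good, and its negative part is bounded by Lemma \ref{negative}. So its total variation is at most $Cnq^{Nn}/L$, and
$$\Bigl|\nu_L(f\circ\Lambda)-\sum_{\Psi x=x}f(\Lambda x)\Bigr|\leq CAn\,q^{Nn}/L .$$
Adding the error of Lemma \ref{compare} gives $O(A(n+A)q^{Nn-m/4})$. \qed

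\section{Equidistribution of periodic points}

This section proves the following form of Theorem \ref{B}. Weak convergence and mixing follow from it because model functions are dense.

\subsection{Convergence}

\begin{thm}\label{equi}
There is a $\Phi$-invariant probability measure $\mu_\infty$ on $\bM$ such that for $f,f'\in\cT_A$:
\begin{enumerate}
\item $|\mu_n(f)-\mu_\infty(f)|\leq CA^2q^{-n/9}$;
\item $\tr(B_l(f)\Pi)=\mu_\infty(f)+O_A(q^{-l/5})$;
\item $\mu_\infty(f\cdot f'\circ\Phi^j)=\mu_\infty(f)\mu_\infty(f')+O_A(q^{-j/15})$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1) and (2)]
By Proposition \ref{spectrum} there is a polynomial $R$, with roots of absolute value at most $q^{-1/2}$, such that $R(1)=1$, $(B-1)R(B)=0$ and $\Pi=R(B)$. Put $a_n=q^{-Nn}\sum_{\Fix_n}f$, so that $|a_n|\le CA$. The set $\Fix_n$ is permuted by $\Phi$. So Theorem \ref{lefschetz} with two segments, weighted by $f$ and $1$, gives
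\begin{equation}\label{two}
\tr(B_l(f)B^j)=a_{l+j}+O\bigl(A^2(l+j)q^{-\min(l,j)/4}\bigr).
\end{equation}
Let $\mathsf S$ be the shift operator on sequences. As a function of $j$, the left side is killed by $(\mathsf S-1)R(\mathsf S)$. Taking $l=\lfloor n/2\rfloor$ we get
$$\bigl((\mathsf S-1)R(\mathsf S)a\bigr)_n=O(A^2q^{-n/9}).$$
So $R(\mathsf S)a$ converges, at this rate, to a limit $\mu_\infty(f)$. The roots of $R$ are smaller than $q^{-1/9}$ in absolute value. Solving the recurrence therefore gives $a_n=\mu_\infty(f)+O(A^2q^{-n/9})$. With the estimate for $\#\Fix_n$ this proves (1). The limit is an invariant probability measure because each $\mu_n$ is. Part (2) follows from \eqref{two} and $\Pi=R(B)B^l$.
\end{proof}

\subsection{Mixing}

\begin{proof}[Proof of (3)]
Put $t(a,b)=\tr(B_l(f)B^aB_l(f')B^b)$. Apply Theorem \ref{lefschetz} to four segments of lengths $l,a,l,b$ with weights $f,1,f',1$. For $a,b\geq l$ it gives
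\begin{equation}\label{four}
t(a,b)=\mu_{2l+a+b}(f\cdot f'\circ\Phi^{l+a})+O_A\bigl((a+b)q^{-l/4}\bigr).
\end{equation}
In particular $t(a,b)=O_A(1)$ when $a$ and $b$ lie between $l$ and $l+\deg R$. For $a\geq2l$, the operator $B^a-\Pi$ is a linear combination of $B^l,\dots,B^{l+\deg R}$ with coefficients $O(q^{-l/3})$, and $\Pi$ is such a combination with bounded coefficients. Hence for $a,b\geq2l$
$$t(a,b)=\tr\bigl(B_l(f)\Pi B_l(f')\Pi\bigr)+O_A(q^{-l/3}).$$
As $\Pi$ has rank one and lives in even degree, this trace is $\tr(B_l(f)\Pi)\,\tr(B_l(f')\Pi)$. By (2) it equals $\mu_\infty(f)\mu_\infty(f')+O_A(q^{-l/5})$.

Take $l=\lfloor j/3\rfloor$ and $a=j-l$, and choose $b$ so that $2l+a+b=45j$. By Lemma \ref{test} the function $f\cdot f'\circ\Phi^j$ lies in $\cT_{CA^2q^{2j}}$. So by (1) we may replace $\mu_{45j}$ by $\mu_\infty$ in \eqref{four}, with an error $O_A(q^{4j-5j})$.
\end{proof}

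\section{Applications to Newton polygons}

\subsection{The Frobenius cocycle}
If $y$ is the generic point, let $\fU$ be an affine chart away from $\infty$ with a lift of Frobenius. If $y$ is rational, let $\fU=\mathrm{Spf}\,W$ be a lift of $y$ fixed by a local lift of Frobenius. By the definition of $\Phi$ there are horizontal isomorphisms, unique up to a scalar, whose restrictions to $\fU$ we write as
$$\phi_j(x):F^{j*}H_x[1/p]\longrightarrow H_{\Phi^jx}[1/p].$$
Using the Gauss norms of the lattices we put, for $0\leq i\leq r$,
$$\lambda_{i,j}(x)=\log_q\|\wedge^i\phi_j(x)\|-\frac ir\log_q|\det\phi_j(x)| .$$
This does not depend on the scalar. It is concave in $i$, vanishes for $i=0$ and $i=r$, and is subadditive along orbits. If $x\in\Fix_n$ corresponds to $\sigma$, the Dieudonn\'e--Manin classification gives
\begin{equation}\label{slopes}
\lambda_i(x):=\lim_{j\to\infty}\lambda_{i,j}(x)/j=\sP_y(\sigma)(r-i).
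\end{equation}

\begin{lem}\label{cocycletest}
We have $0\leq\lambda_{i,j}\leq Cj$ and $\lambda_{i,j}\in\cT_{Cq^j}$.
\end{lem}

\begin{proof}
Put $\mathbb H_i=(\wedge^iH)^{\otimes r}\otimes(\det H)^{-i}$. Then $\phi_j$ induces a canonical section $\xi_j$ of $\Hom(F^{j*}\mathbb H_i,\Phi^{j*}\mathbb H_i)[1/p]$, and $r\lambda_{i,j}=\log_q\|\xi_j\|$. By Lemma \ref{content} this is a model function, and $C(\theta+\Phi^{j*}\theta)+dd^c\lambda_{i,j}$ is nef. The bounds follow from concavity and subadditivity. The section $\xi_j$ is a composite of $j$ pull-backs of $\xi_1$, which has bounded denominators, and $\|\xi_j\|\geq1$. By Proposition \ref{Phi}(3) its norm is therefore the same at points congruent modulo $p^{Cj}$. So $\lambda_{i,j}+Cu_j$ and $Cu_j$ have level $O(q^j)$.
\end{proof}

\subsection{Existence of the limit polygon}
The measure $\mu_\infty$ is ergodic. By Kingman's theorem \cite{Ki}, $\lambda_{i,j}/j$ converges in $L^1(\mu_\infty)$ to a constant $\lambda_i$, which is concave in $i$. We define
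$$\sP_y^\infty(r-i)=\lambda_i .$$

\begin{proof}[Proof of the first part of Theorem \ref{A}]
Divide $\mathbb Z/n$ into $40$ consecutive blocks, whose lengths differ from $j_0=n/40$ by at most one. Let $j$ be the length of one block or of two adjacent blocks. By Lemmas \ref{test} and \ref{cocycletest} and Theorem \ref{equi}(1),
$$\mu_n\bigl(|\lambda_{i,j}/j-\lambda_i|\bigr)=\mu_\infty\bigl(|\lambda_{i,j}/j-\lambda_i|\bigr)+O(q^{n/10-n/9})\longrightarrow0 .$$
Fix a small $\varepsilon>0$. For all but $o(\#\Fix_n)$ points $x\in\Fix_n$, we therefore have $|\lambda_{i,j}-j\lambda_i|\leq\varepsilon j_0$ for all $i$, on every block and every pair of adjacent blocks of the orbit of $x$. Let $x$ be such a point. Subadditivity gives $\lambda_i(x)\leq\lambda_i+\varepsilon$.

For the lower bound we use an ultrametric form of the avalanche principle of Goldstein and Schlag \cite{GS}. Suppose first that $\kappa=2\lambda_i-\lambda_{i-1}-\lambda_{i+1}>0$. Along the orbit, repeated periodically, $\wedge^i\phi$ is a product of matrices $T_1,T_2,\dots$, one for each block. They are twisted by powers of Frobenius, which are isometries. Rescale them to have norm one, and put $\varsigma=q^{-3\varepsilon j_0}$. Then $\|T_{a+1}T_a\|\geq\varsigma$. The second singular value of $T_a$ is at most $q^{-\kappa(j_0-1)+4\varepsilon j_0}$, which is less than $\varsigma^2$ for small $\varepsilon$ and large $n$. So we can write
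$$T_a=v_a\otimes l_a+R_a,\qquad\|v_a\|=\|l_a\|=1,\qquad\|R_a\|<\varsigma^2,$$
and then $|l_{a+1}(v_a)|\geq\varsigma$. If $\|v-v_a\|<\varsigma$, it follows that $T_{a+1}v=c'v'$ with $|c'|\geq\varsigma$ and $\|v'-v_{a+1}\|<\varsigma$. By induction $\|T_a\cdots T_1\|\geq\varsigma^{a}$. Undoing the rescaling gives $\lambda_i(x)\geq\lambda_i-4\varepsilon$.

This covers the vertices of the limit polygon. Between two vertices $\lambda_i$ is linear in $i$ and $\lambda_i(x)$ is concave, so the lower bound holds for all $i$. We conclude by \eqref{slopes}.
\end{proof}

\subsection{The generic limit polygon is not a straight line}
Let $y$ be the generic point. The upper bound in Theorem \ref{A} follows from \cite{DK}. By concavity the lower bound is equivalent to $\lambda_1>0$. It follows from the next two propositions, by averaging the first over $\Fix_n$ and letting $n\to\infty$.

\begin{prop}
For $x\in\Fix_n$ we have $\frac1n\sum_{j<n}e(\Phi^jx)\leq C\lambda_1(x)$.
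\end{prop}

\begin{proof}
Let $x_j=\Phi^{-j}x$ run backwards through the cycle, and let $H_j$ be its stable lattice over $O$. Identify $F^\sharp H_{j+1}[1/p]$ with $H_j[1/p]$. Put $E_0=H_0$, and let $E_{j+1}$ be the largest lattice in $H_{j+1}[1/p]$ with $F^\sharp E_{j+1}\subset E_j$. It exists because $F^\sharp$ commutes with sums and reflexive hulls. Let $\iota_j$ be the valuation of the determinant of this inclusion at the generic point of $X$. By induction $E_j$ is the largest lattice with $(F^\sharp)^jE_j\subset H_0$. Comparing it with the largest multiple of $H_j$ with this property, we get
\begin{equation}\label{index}
\iota_0+\dots+\iota_{j-1}\leq r\,v(q)\,\lambda_{1,j}(x_j).
\end{equation}

We claim that the reductions $\overline E_j$ have bounded instability. We subtract $d/r$ from all slopes. Recall that $F^\sharp$ multiplies $\mu_{max}$ and $\mu_{min}$ by $q$ up to a bounded error; this follows from \cite[Lemma 5.1.1]{JP}. A step of the Harder--Narasimhan filtration of $\overline E_{j+1}$ at which the slope drops by more than $2g-2$ is horizontal. So the smallest non-zero horizontal step $S$ satisfies
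$$\mu_{min}(S)\geq\mu_{max}(\overline E_{j+1})-(r-1)(2g-2).$$
The map $F^\sharp S\to\overline E_j$ is not zero. Otherwise $\varpi^{-1}$ times the inverse image of $S$ in $E_{j+1}$ would be a larger lattice with the defining property of $E_{j+1}$. Hence $\mu_{max}(\overline E_{j+1})\leq\mu_{max}(\overline E_j)/q+C$. Stable connections form a bounded family, so $\mu_{max}(\overline E_0)\le C$, and the claim follows.

Filter $E_j/F^\sharp E_{j+1}$ by the kernels of the powers of $\varpi$. The layers are subsheaves of $F^\sharp\overline E_{j+1}$. So the claim gives $\delta(F^\sharp E_{j+1},E_j)\leq C\iota_j$. Put $\eta_j=\delta(E_j,H_j)$, so that $\eta_j\geq0$ and $\eta_0=0$. Computing $\delta(F^\sharp E_{j+1},H_j)$ in two ways with \eqref{cocycle}, we find
$$q\eta_{j+1}+e(x_{j+1})=\delta(F^\sharp E_{j+1},E_j)+\eta_j\leq C\iota_j+\eta_j .$$
Summing gives $e(x_1)+\dots+e(x_j)\leq C(\iota_0+\dots+\iota_{j-1})$. Now use \eqref{index}, and let $j$ tend to infinity through multiples of $n$.
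\end{proof}

\begin{prop}
We have $\mu_\infty(e)>0$.
\end{prop}

\begin{proof}
Let $Z=h^{-1}(b)$ be a general fibre of the Hitchin morphism. It is a torsor under the Jacobian of the spectral curve. Up to a twist from $Z$, the bundle $H$ on $X\times Z$ is the direct image of a fixed splitting module tensored with the Poincar\'e bundle \cite{BB,Gr}. By Riemann--Roch the restriction of $\mathrm{ch}_j^{(i)}$ therefore lies in $H^i(Z)$. So all generators other than $\mathrm{ch}_1^{(1)}$ and $\theta$ vanish on $Z$. By the proof of Proposition \ref{spectrum}(2), this implies that
$$\langle Z,B\xi\rangle=\langle Z,\xi\rangle,\qquad\Pi\xi=\frac{\langle Z,\xi\rangle}{\langle Z,\theta^N\rangle}\,\theta^N\qquad(\xi\in H^*(M)).$$

For a component $Y$ of a model let $Y_b$ be the general fibre of $h\circ\pi$ on $Y$. It is a proper cycle of dimension $N$, possibly zero. Put
$$\int_Zf\,\alpha_1\cdots\alpha_N=\sum_Ym_Yf(Y)\,(\alpha_1\cdots\alpha_N\cdot Y_b).$$
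Lemma \ref{stokes} holds for these integrals, with the same proof and without conditions on supports. Put $\omega_j=q^{-j}\Phi^{j*}\theta$. Theorem \ref{equi}(2) now reads
\begin{equation}\label{formula}
\mu_\infty(f)=\frac1{\langle Z,\theta^N\rangle}\,\lim_{m\to\infty}\int_Z(f\circ\Phi^m)\,\omega_{2m}^N .
\end{equation}

For $\omega_m+dd^c\varphi$ nef, consider the energy
$$\mathsf E(\varphi)=\frac1{N+1}\sum_{i=0}^N\int_Z\varphi\,(\omega_m+dd^c\varphi)^i\,\omega_m^{N-i}.$$
As in \cite{BFJ}, Lemma \ref{stokes}(1) expresses $\mathsf E(\varphi')-\mathsf E(\varphi)$ as the integral of $\varphi'-\varphi$ against a positive measure. So $\mathsf E$ is increasing. Integrating Lemma \ref{stokes}(3) over the level sets of $\varphi$ gives $\int_Z\varphi\,dd^c\varphi\cdot S\leq0$. So the terms of the sum decrease with $i$. Apply this to
$$\varphi=-r\sum_{j=m}^{2m-1}q^{-j-1}e\circ\Phi^j\ \leq\ \varphi'=-rq^{-m-1}e\circ\Phi^m\ \leq\ 0 .$$
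By Proposition \ref{theta} the corresponding classes are $\omega_{2m}$ and $\omega_{m+1}$. We obtain
$$\int_Z\varphi\,\omega_{2m}^N\leq\mathsf E(\varphi)\leq\mathsf E(\varphi')\leq\frac1{N+1}\int_Z\varphi'\,\omega_{m+1}^N .$$
Multiply by $-q^{m+1}/r$ and use \eqref{formula}. This gives
\begin{equation}\label{energy}
\limsup_{m\to\infty}\int_Z(e\circ\Phi^m)\,\omega_{m+1}^N\leq(N+1)\frac q{q-1}\,\langle Z,\theta^N\rangle\,\mu_\infty(e).
\end{equation}

Suppose that $\mu_\infty(e)=0$. Consider the effective $N$-cycles
$$Z_m=q^{-N(m+1)}\,\Phi^{m+1}_*\Bigl(\sum m_YY_b\Bigr)$$
on $\cN$. They satisfy $\langle Z_m,\xi\rangle=\langle Z,B^{m+1}\xi\rangle=\langle Z,\xi\rangle$ for all $\xi$. By \eqref{energy} and the last assertion of Proposition \ref{theta}, the coefficient in $Z_m$ of every component of $\cN$ on which the $p$-curvature is not identically zero tends to $0$. By Cartier descent only one component remains, the moduli space $\mathcal U$ of stable bundles of rank $r$ and degree $d/p$ on the Frobenius twist of $X$. So $\langle Z,\cdot\rangle$ is a positive multiple of $\langle\mathcal U,\cdot\rangle$.

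The classes $\mathrm{ch}_j^{(i)}$ generate the cohomology of the smooth projective variety $\mathcal U$, and $\mathrm{ch}_2^{(1)}$ does not vanish on it. This is proved in \cite{AB} over $\mathbb C$, and it holds here by smooth specialization. By Poincar\'e duality some multiple of a class $\mathrm{ch}_2^{(1)}$ pairs non-trivially with $\mathcal U$. But it vanishes on $Z$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{A}.

\begin{ques}
Do Theorems \ref{A} and \ref{B} hold for everywhere unramified local systems of rank $r$? How does the generic limit polygon vary with the curve, and what mass does $\mu_\infty$ give to the connections whose reduction is unstable with a given Harder--Narasimhan polygon?
\end{ques}

\end{document}
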